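\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Proposition}[Theo]{Proposition}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Definition}[Theo]{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\div{\mathrm{div}}
\def\p{\partial}
\def\d{\mathfrak d}
\def\a{\mathfrak a}
\def\K{\mathcal K}
\def\N{\mathcal N}
\def\E{\mathcal E}
\def\X{\mathcal X}
\def\cS{\mathcal S}
\def\cL{\mathcal L}
\def\f{\mathsf f}
\def\g{\mathsf g}
\def\A{\mathsf A}
\def\la{\lessapprox}
\def\osc{{\rm osc}}
\def\rad{{\rm rad}}

\title[Nonlinear lifetime of shape oscillations]{The nonlinear lifetime of shape oscillations of a bubble in a compressible liquid with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the linearized approximation, shape oscillations of a gas bubble in an inviscid, slightly compressible liquid were shown in \cite{CTW} to last for a time $\sim\exp(B\,We/\epsilon^2)$, where $\epsilon$ is the Mach number. In this paper we treat the full free boundary Euler equations. Centrally symmetric perturbations of size $\delta\le(\epsilon^2/We)^K$ remain smooth up to any fixed power of $1/\delta$. Every axisymmetric perturbation of this kind has lifetime at most $\delta^{-2-o(1)}$, because it emits sound at twice its frequency. The exponent $2$ is sharp. Axisymmetry cannot be dropped: there are rotating oscillations which outlive any given power of $1/\delta$.
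\end{abstract}
\maketitle

\section{Introduction and outline}

A gas bubble that is displaced from its spherical shape oscillates under surface tension. If the liquid around it is compressible, the oscillation loses energy to sound. We ask how long it lasts when the liquid is inviscid and the flow is irrotational.

In the linearized approximation the answer is known. Shapiro and Weinstein \cite{SW} proved decay like $e^{-\Gamma t}$, and Costin, Tanveer and Weinstein \cite{CTW} proved that
\begin{equation}\label{CTWlaw}
\Gamma=\frac{A_\epsilon We}{\epsilon^3}\exp\Big(-\frac{B\,We}{\epsilon^2}\Big),\qquad B\approx0.26924 ,
\end{equation}
where $\epsilon\ll1$ is the Mach number, $We$ is the Weber number, and $A_\epsilon$ has a positive limit. The slowest modes are subsonic capillary waves of degree $l\sim We/\epsilon^2$, which reach the far field only by tunnelling.

Longuet-Higgins \cite{LH} found a competing mechanism by a formal expansion. At second order, a standing shape oscillation acts as a monopole source of sound at twice its frequency. This radiation is invisible to linear theory, but it involves no tunnelling. The two pictures are contrasted in \cite{SW}, where the nonlinear problem is left open.

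{\it The purpose of this article is to prove, for the full equations, that second-harmonic radiation limits the lifetime of axisymmetric oscillations to a power of their amplitude, and to find that power.}
\medskip

We choose units in which the equilibrium radius, density and sound speed equal one.\footnote{Our time variable is that of \cite{CTW} divided by $\epsilon$.} The small parameter is then
\[\sigma=\epsilon^2/We .\]
The liquid occupies $r>1+\eta(t,\Omega)$, $\Omega\in S^2$, and has velocity $\nabla\varphi$.
\medskip

\noindent{\bf The Free Boundary Problem}
\begin{subequations}\label{euler}
\begin{align}
&\rho_t+\div(\rho\nabla\varphi)=0,\quad \rho=P'(h),\quad h=-\varphi_t-\tfrac12|\nabla\varphi|^2, &&r>1+\eta,\label{mass}\\
&\eta_t+r^{-2}\nabla_S\eta\cdot\nabla_S\varphi=\varphi_r,&&r=1+\eta,\label{kin}\\
&P(h)=\sigma\big(\Pi(V)-\mathcal H\big),&&r=1+\eta.\label{dyn}
\end{align}
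\end{subequations}
Equation \eqref{mass} combines conservation of mass with Bernoulli's law; $P$ is the excess pressure as a function of the enthalpy $h$. Equation \eqref{kin} says that the surface moves with the liquid. In the Laplace--Young law \eqref{dyn}, $V$ is the volume of the bubble, $\sigma\Pi(V)$ is the excess pressure of the gas, and $\mathcal H$ is the sum of the principal curvatures. The smooth functions $P$ and $\Pi$ are fixed, with
\begin{gather*}
P(0)=0,\quad P'(0)=P''(0)=1,\quad b:=1-P'''(0)\ge0,\\
\Pi(4\pi/3)=2,\quad k:=-4\pi\Pi'(4\pi/3)>2 .
\end{gather*}
The number $b$ is the second derivative of pressure with respect to density. These conditions hold for a Tait liquid and a polytropic gas. The linearization of \eqref{euler} is the system of \cite{SW,CTW}:
\begin{equation}\label{lin}
\varphi_{tt}=\Delta\varphi\quad(r>1),\qquad \varphi_r=\eta_t,\quad\varphi_t=\K\eta\quad(r=1).
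\end{equation}
Here $\K\eta=\sigma(k\langle\eta\rangle-\Delta_S\eta-2\eta)$, and $\langle\cdot\rangle$ is the mean over $S^2$. On harmonics of degree $l$, $\K=\sigma\lambda_l$, where $\lambda_0=k-2$ and $\lambda_l=(l-1)(l+2)$ for $l\ge1$.

All our solutions are {\it even}, that is, invariant under $x\mapsto-x$. This holds the bubble at the origin, as the centre of mass constraint does in \cite{CTW}. Fix a smooth cutoff $\chi$ which equals $1$ on $[0,3/2]$ and $0$ on $[2,\infty)$, and put
\[u=(\tilde\varphi,\eta),\qquad\tilde\varphi(t,y)=\varphi\big(t,y+\chi(r)\eta\,\Omega\big),\qquad y=r\Omega,\ r\ge1 .\]
We say that even data {\it have size $\delta$} if they generate a formal solution $\sum t^ju_j/j!$ with smooth coefficients, vanishing for $r\ge3$, such that $\|u_j\|_{C^N}\le\delta$ for $j\le N$. The existence of this series is the usual compatibility condition. We measure the oscillation by
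\[\mathcal A(t)=\|\eta(t)\|_{C^2}+\|\nabla_{t,x}\varphi(t)\|_{L^\infty}.\]
Our main result is the following.

\begin{Theo}\label{main}
Fix $M\ge3$ and $\theta\in(0,1/10)$. There are $N,K,\sigma_0$ with the following property. If $\sigma\le\sigma_0$ and $\delta\le\sigma^K$, then data of size $\delta$ generate a unique smooth even solution of \eqref{euler} for $0\le t\le\delta^{-M}$, and $\mathcal A(t)\le\delta^{1-\theta}$. If the data are axisymmetric, then
\begin{equation}\label{L4}
\int_0^{\delta^{-M}}\mathcal A(t)^4\,dt\le\delta^{2-\theta}.
\end{equation}
In particular, the total time during which $\mathcal A(t)\ge\delta^{1+\theta}$ is at most $\delta^{-2-5\theta}$.
\end{Theo}

Thus if $\delta$ is a high power of $\epsilon$, the lifetime is at most a power of $1/\epsilon$. The bound is smaller than the linear lifetime as long as $\delta\ge e^{-c/\sigma}$, with $c<B/2$ and $\theta$ small. Since $K$ may be taken much larger than $N/\theta$, it applies to the slowest modes of \eqref{CTWlaw}. The second theorem shows that neither the exponent nor the symmetry hypothesis is an artefact of the proof.

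\begin{Theo}\label{sharp}
In Theorem \ref{main}, let $N$ and then $K$ be large enough, let $\delta=\sigma^K$, and let $\sigma$ be sufficiently small.
\begin{itemize}
\item[(a)] There are axisymmetric data of size $\delta$ for which $\|\eta(t)\|_{L^2}\ge\delta^{1+\theta}$ on a set of times of measure at least $\delta^{-2+\theta}$.
\item[(b)] There are non-axisymmetric data of size $\delta$ for which $\|\eta(t)\|_{H^1}\ge c\delta$ for all $0\le t\le\delta^{-M}$, with $c>0$ independent of $\sigma$.
\end{itemize}
\end{Theo}

The closest nonlinear result is that of Zou \cite{Z}, who proved almost global existence and decay for spherically symmetric solutions. These have no shape modes. Local well-posedness without symmetry, for related compressible problems with surface tension, is in \cite{CHS,LZ}, and a recent linear theory is \cite{LS}. Damping by a nonlinear Fermi golden rule goes back to Sigal \cite{Si} and to Soffer and Weinstein \cite{SoW}; see also \cite{BC,LP}. Those works concern semilinear equations, and they assume that a coupling coefficient does not vanish. Here the problem is quasilinear, the boundary is free, and the number of nearly trapped modes is unbounded as $\sigma\to0$. We prove that the coefficient is nonzero for all of these modes.

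\begin{Remark}{\rm The exponent $K$ is large and is not optimized. Decay is proved in the integrated sense \eqref{L4}, and nothing is claimed after time $\delta^{-M}$.}\end{Remark}

\section{Proof of Theorem \ref{main}}

We write \eqref{euler} as $\N(u)=0$, where
\[\N_0=\rho_t+\div(\rho\nabla\varphi),\quad\N_1=\rho(\nabla\varphi\cdot{\bf n}-v_n),\quad\N_2=P(h)-\sigma(\Pi(V)-\mathcal H)\]
are expressed in the variables $(t,y)$. Here ${\bf n}$ is the unit normal pointing into the liquid and $v_n$ is the normal speed of the surface. Let $\p=(\p_t,\nabla_y)$. Let $Z$ denote $\p_t$ or a generator of rotations; these are symmetries of $\N$. Let $\bar Z$ denote $Z$ or $\p_r$. Put $Du=(\p\tilde\varphi,\eta,\p\eta)$, where the last two entries are taken constant in $r$ and cut off in $2<r<3$.

The energy
\[E=\int\big(\tfrac12\rho|\nabla\varphi|^2+\rho h-P\big)dx+\sigma\Big({\rm Area}-4\pi-\int_{4\pi/3}^V\Pi\Big)\]
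is conserved. Even functions contain no harmonics of degree one, so for small solutions
\begin{equation}\label{energy}
E\approx\|\nabla_{t,x}\varphi(t)\|_{L^2}^2+\sigma\|\eta(t)\|_{H^1}^2 .
\end{equation}
By Borel's lemma, the formal solution is the Taylor series of a smooth function on $t\le0$ which vanishes for $t\le-1$ and is $O(\delta)$ in $C^N$. We therefore regard $u$ as a solution of $\N(u)=f$ which vanishes for $t\le-1$, where $f$ is supported in $-1\le t\le0$. By finite speed of propagation, we may work with functions supported in $r\le5+2t$.

Theorem \ref{main} follows from the next two propositions on renaming $\theta$.

\begin{Proposition}\label{exist}
Given $M,\theta,n$, there are $N,K,\sigma_0$ such that, for $\sigma\le\sigma_0$ and $\delta\le\sigma^K$, a unique smooth even solution exists for $t\le\delta^{-M}$, and $r|\bar Z^jDu|\le\delta^{1-\theta}$ for $j\le n$.
\end{Proposition}

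\begin{Proposition}\label{decay}
If in addition the data are axisymmetric, $\theta$ is small, and $n$ and $K$ are large, then $\int_0^{\delta^{-M}}\mathcal A^4dt\le\delta^{2-C\theta}$.
\end{Proposition}

\begin{Definition}{\rm
Constants $C$ in exponents are absolute. Multiplicative constants may depend on all fixed parameters, but not on $\sigma$ or $\delta$. We write $\|\cdot\|$ for the $L^2$ norm in space and time, and $\|\cdot\|_\p$ for that on $r=1$. In Sections \ref{sec-lin} and \ref{sec-exist}, $X\lesssim Y$ means $X\le C\sigma^{-C}Y$. From Section \ref{sec-modes} on, $\nu=\delta^\theta\le\sigma$, and $X\la Y$ means $X\le\nu^{-C}Y$.}
\end{Definition}

\noindent{\bf Outline of the proof:} In Section \ref{sec-lin} we estimate the linearized problem with no loss of derivatives and with constants polynomial in $1/\sigma$. The trapped modes are left in a lower order term. In Section \ref{sec-exist} we interpolate between this estimate and the conserved energy, which gives Proposition \ref{exist}. In Section \ref{sec-modes} we split the solution into weakly damped modes and a square integrable remainder. In Section \ref{sec-axi} we show that each of these modes radiates a second harmonic, and prove Proposition \ref{decay} and Theorem \ref{sharp}(a). Theorem \ref{sharp}(b) is proved in Section \ref{sec-rot}. The facts we need about Hankel functions are in Section \ref{app}.

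\section{Derivation of estimates for the linearized system}\label{sec-lin}

Let $u$ be any smooth even function, not necessarily a solution, with
\begin{equation}\label{small}
r|\bar Z^jDu|\le\d,\qquad j\le n_0,
\end{equation}
where $n_0$ is a large absolute constant. We study the equation $\N'(u)\dot u=(f_0,f_1,f_2)$ for $\dot u=(\dot\varphi,\dot\eta)$. Coefficients denoted by $O(\cdot)$ obey the stated bound together with as many derivatives as we use.

Following Alinhac \cite{Al}, we introduce the variation $\psi=\dot\varphi-\chi\dot\eta\,\varphi_r$ of the Eulerian potential, and the normal displacement $\zeta_n=\dot\eta\,\Omega\cdot{\bf n}$. The variation of $(\rho,\rho\nabla\varphi)$ at fixed $x$ is a symmetric matrix applied to $\nabla_{t,x}\psi$. Let $G$ be this matrix, pulled back to $(t,y)$ as a density. Then $G={\rm diag}(-1,1,1,1)+O(\d/r)$.

Put $s=\nabla\varphi\cdot{\bf n}-v_n$. The field $D_w=\p_t+(\nabla\varphi-s{\bf n})\cdot\nabla$ is tangent to the moving surface, so it equals $\p_t+w\cdot\nabla_S$ with $w=O(\d)$. Up to terms $O(\d)\dot\eta$, the variations of $\N_1$ and $\N_2$ are
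\begin{gather*}
\mathcal B-\rho D_w\zeta_n,\qquad\text{where }\mathcal B=\rho\p_{\bf n}\psi-P''(h)s(D_w\psi+s\p_{\bf n}\psi),\\
-\rho(D_w\psi+s\p_{\bf n}\psi)-\sigma\Pi'(V)\int\zeta_n\,dS-\sigma(\Delta_{\rm surf}+|II|^2)\zeta_n .
\end{gather*}
If $\jmath$ is the area element, then $G^{r\beta}\p_\beta\psi=\jmath\mathcal B$. Set $\zeta=\jmath\rho\zeta_n$. Express $\p_{\bf n}\psi$ through $\mathcal B$ and $D_w\psi$, and then eliminate $\mathcal B$ from the second condition by the first. This gives
\begin{subequations}\label{L}
\begin{align}
\p_\alpha(G^{\alpha\beta}\p_\beta\psi)&=F,&&r>1,\label{La}\\
G^{r\beta}\p_\beta\psi&=\zeta_t+\div_S(w\zeta)+g_1,&&r=1,\label{Lb}\\
\psi_t+w\cdot\nabla_S\psi&=\K\zeta-\sigma\,\div_S(\mathsf a\nabla_S\zeta)+g_2,&&r=1,\label{Lc}
\end{align}
\end{subequations}
where $\mathsf a=O(\d)$ is symmetric and
\begin{equation}\label{sources}
\begin{gathered}
F=O(1)f_0+O(\d)\chi\zeta,\qquad g_1=O(1)f_1+O(\d)\zeta,\\
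g_2=O(1)f_2+O(\d)\big(f_1,\zeta,\p\zeta,\langle O(1)\zeta\rangle\big).
\end{gathered}
\end{equation}

At high frequency \eqref{L} resembles a Neumann problem. The following lemma controls it near the boundary. It uses a multiplier adapted to the Airy scale, which is familiar from the study of boundary traces \cite{Ta}.

Let $\Sigma=\mathbb R\times S^2$. Choose a smooth $q$ equal to $1$ on $[0,1/20]$ and $0$ on $[1/10,\infty)$. For $\gamma\ge0$ put
\[Q_\gamma=q\big((1-\Delta_S)(1+\gamma^2-\p_t^2-\Delta_S)^{-1}\big).\]
Let $\tau$ be the time frequency and $\mathsf L=l(l+1)$. Then $9(1+\mathsf L)\le\gamma^2+\tau^2$ on the support of $Q_\gamma$, and $\gamma^2+\tau^2\le19(1+\mathsf L)$ on that of $1-Q_\gamma$.

\begin{Lemma}\label{collar}
Let $U_{rr}+\A(r)U=F_*$ on $(1,3)\times\Sigma$, where
\[\A=-\p_t^2+r^{-2}\Delta_S+\div_\Sigma(\mathsf h\nabla_\Sigma)\]
and $\mathsf h=O(\d)$ is symmetric and small. Put
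\[\mathcal R=\|F_*\|\|U\|_{H^1}+\d\|U\|_{H^1}^2+\|\p U\|^2_{2<r<3}+(1+\gamma^2)(\|U\|^2+\|U\|_\p^2).\]
Then
\begin{align}
\|\p Q_\gamma U\|_\p^2+\|\p Q_\gamma U\|^2_{r<2}&\le C\mathcal R,\label{hyp}\\
\|\p(1-Q_0)U\|^2_{r<2}&\le C\mathcal R+C\|(1-Q_0)U_r\|_\p^2 .\label{gla}
\end{align}
\end{Lemma}

\begin{proof}
Take a dyadic partition $\sum\chi_\lambda^2=1$ in the frequency $(1-\p_t^2-\Delta_S)^{1/2}$, and put $P_\lambda=(1-Q_0)\chi_\lambda$. The operators $Q_\gamma$ and $\sum\pm P_\lambda$ are uniformly pseudodifferential of order zero \cite[Ch.~XII]{Tay}. Averaging over the signs, we get
\[\|[\A,Q_\gamma]U\|^2+\sum_\lambda\|[\A,P_\lambda]U\|^2\le C\d^2\|U\|_{H^1}^2 .\]
So the commutators may be included in the source. In the rest of the proof, norms and inner products are in $L^2(\Sigma)$ at fixed $r$. Let $W_{rr}+\A W=F_W$, and let $\f(r)$ vanish near $r=3$. Note that
\[(\A'W,W)=2r^{-3}\|\nabla_SW\|^2+O(\d)\|\nabla_\Sigma W\|^2 .\]

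The multiplier $2\f W_r$ gives, with $e=\|W_r\|^2+(\A W,W)$,
\[\f(1)e(1)+\int\big[\f'e+\f(\A'W,W)\big]dr=-2\int\f(F_W,W_r)\,dr .\]
For $W=Q_\gamma U$ we have $e\ge c\|\p W\|^2-C\gamma^2\|W\|^2$. Taking $\f=r$ on $[1,2]$ yields \eqref{hyp}.

If $\f(1)=\f''(1)=0$, the multiplier $2\f W_r+\f'W$ gives
\begin{multline*}
\int\big[2\f'\|W_r\|^2+\f(\A'W,W)-\tfrac12\f'''\|W\|^2\big]dr\\
=-\f'(1)(W,W_r)|_{r=1}-\int(F_W,2\f W_r+\f'W)\,dr .
\end{multline*}
Let $W=P_\lambda U$ with $\lambda$ large, so that $(\A'W,W)\ge c\lambda^2\|W\|^2$. Put $s=C_*\lambda^{-2/3}$, and on $[1,2]$ take $\f=r-1+\f_0((r-1)/s)$. Here $\f_0$ is nondecreasing, equals $x$ on $[0,2]$, and is constant for $x\ge3$. On $[1,2]$, $\f'''$ is $O(\lambda^2/C_*^3)$ and is supported where $\f\ge1$. So its term is absorbed when $C_*$ is large, and the integral over $[1,2]$ on the left controls
\[\mathcal G=\int_1^2\|W_r\|^2+s^{-1}\int_1^{1+2s}\|W_r\|^2+\lambda^2\int_{1+s}^2\|W\|^2 .\]
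For $1\le r\le1+s$,
\[\|W(r)\|^2\le Cs^{-1}\int_{1+s}^{1+2s}\|W\|^2+Cs\int_1^{1+2s}\|W_r\|^2\le Cs^2\mathcal G .\]
Hence $\lambda^2\int_1^2\|W\|^2\le C\mathcal G$, and the boundary term is at most $C\mathcal G^{1/2}\|W_r(1)\|$. For bounded $\lambda$, use $\f=r-1$ on $[1,2]$. Summation over $\lambda$ gives \eqref{gla}.
\end{proof}

In the next statement all norms are over $t\le t_0$ and carry a weight $m(t)$. We write $\|f_1\|_*$ for the least $H^1$ norm of an extension of $f_1$ supported in $1\le r\le2$.

\begin{Proposition}\label{linear}
Let $0<\mu<1$, $T\ge2$ and $0\le t_0\le T$. Suppose that \eqref{small} holds for $t\le t_0$ with $\d\le\sigma^CT^{-2\mu}$, and that $\sigma$ is small. For smooth even $f$ vanishing for $t\le-1$, the equation $\N'(u)\dot u=f$ has a unique smooth even solution vanishing for $t\le-1$. With $m=1$,
\begin{equation}\label{long}
\|r^{-1/2}D\dot u\|\lesssim T^{2\mu}\big(\|r^{1/2}f_0\|+\|f_1\|_*+\|f_2\|+\|r^{-3/2}\dot\varphi\|+\|\dot\eta\|\big).
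\end{equation}
With $m=e^{-\gamma t}$, uniformly in $\gamma\ge1$,
\begin{equation}\label{short}
\|D\dot u\|+\gamma^{1/2}\|(\dot\eta,\nabla_S\dot\eta)\|\lesssim\gamma^{-1/2}(\|f_0\|+\|f_1\|_*)+\|f_2\| .
\end{equation}
\end{Proposition}

\begin{proof}
Extend the coefficients and sources past $t_0$ by reflection, so that the coefficients take their equilibrium values and the sources vanish for $t\ge t_0+1$. By causality we may work on the whole line. For \eqref{long} we replace $m$ by a weight with $-m'/m=\gamma(t)$, where $\gamma$ increases smoothly from $1/T$ for $t\le t_0-1$ to $1$ for $t\ge t_0$. Then $m\approx1$ on $[-1,t_0]$. Put
\begin{gather*}
\E=\|\gamma^{1/2}\p\psi\|+\|\gamma^{1/2}(\zeta,\nabla_S\zeta)\|,\qquad\cL=\|r^{-3/2}\psi\|+\|\zeta\|,\\
\X=\|r^{-1/2}\p\psi\|+\|\p\zeta\|+\cL,\qquad\cS=\|r^{1/2}F\|+\|g_1\|_*+\|g_2\| .
\end{gather*}
It suffices to estimate $(\psi,\zeta)$ by $(F,g_1,g_2)$, since the terms $O(\d)$ in \eqref{sources} can then be absorbed. For constant $\gamma$ we use freely that $\gamma\|v\|\le\|v_t\|$ for any function $v$.

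{\it Energy.} Let
\[\mathsf E=\int\big(\tfrac12G\p\psi\cdot\p\psi-\psi_tG^{0\beta}\p_\beta\psi\big)+\int_{S^2}\big(\tfrac12\zeta\K\zeta+\tfrac\sigma2\mathsf a\nabla_S\zeta\cdot\nabla_S\zeta+\psi\,\div_S(w\zeta)\big).\]
By the trace and Hardy inequalities, $\mathsf E\approx\|\p\psi(t)\|_{L^2}^2+\sigma\|\zeta(t)\|_{H^1}^2$. Multiplying \eqref{La} by $\psi_t$, we find
\begin{multline*}
\mathsf E'=\int\big(\tfrac12G_t\p\psi\cdot\p\psi-F\psi_t\big)\\
+\int_{S^2}\big(\tfrac\sigma2\mathsf a_t\nabla_S\zeta\cdot\nabla_S\zeta+\psi\,\div_S(w_t\zeta)-g_1\psi_t-g_2\zeta_t\big).
\end{multline*}
Integrate against $m^2dt$. Write $g_1\psi_t$ as the integral of an $r$-derivative, and integrate the term containing $\psi_{tr}$ by parts in $t$. Then
\begin{equation}\label{en}
\E^2\lesssim\iint m^2|F\psi_t|+\|g_1\|_*\|\p\psi\|_{r<2}+\|g_2\|\|\zeta_t\|+\d\X^2 .
\end{equation}

{\it Reduction to Lemma \ref{collar}.} In $1<r<3$, transport the coordinates $(t,\Omega)$ from $r=1$ along the conormal field $(G^{r\beta}/G^{rr})\p_\beta$. This changes coordinates by $O(\d)$ and removes the mixed second derivatives. The function $U=mr\psi$ then satisfies the equation of the lemma, with
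\[|F_*|\le Cm\big(|F|+(\d+\gamma)|\p\psi|+(1+\gamma^2)|\psi|\big).\]
By \eqref{Lb}, on $r=1$,
\begin{equation}\label{Ur}
U_r=m\big(\zeta_t+O(\d)(\zeta,\p\zeta)+O(1)g_1+O(1+\gamma)\psi\big).
\end{equation}

{\it Proof of \eqref{short}.} Here $\mathcal R\lesssim\E^2+\gamma^{-1}\|F\|^2$, and $\gamma^2\|\psi\|_\p^2\lesssim\E^2$. So \eqref{hyp} and \eqref{Ur} bound $Q_\gamma(m\zeta_t)$. Since $m\zeta_t=(\p_t+\gamma)(m\zeta)$, the remaining part $(1-Q_\gamma)(m\zeta_t)$ is bounded by $\|(\zeta,\nabla_S\zeta)\|$. Thus
\[\|\zeta_t\|^2\lesssim\E^2+\gamma^{-1}(\|F\|^2+\|g_1\|_*^2),\]
and with \eqref{en} this gives \eqref{short}.

{\it Proof of \eqref{long}.} We use the lemma with parameter $0$. Now $\mathcal R\lesssim\mathcal R_1$, where
\[\mathcal R_1=(\cS+\E+\cL)\X+\cS^2+\d\X^2+\|\p\psi\|^2_{2<r<3}.\]
By \eqref{hyp} and \eqref{Ur}, the squared $H^1(\Sigma)$ norm of $Q_0(m\zeta)$ is $\lesssim\mathcal R_1$. In \eqref{Lc}, every term other than $\K\zeta$ has $H^{-1}(\Sigma)$ norm $\lesssim\|\psi\|_\p+\d\X+\cS$. Since $\K$ is elliptic of order two on the support of $1-Q_0$, the same bound holds for $(1-Q_0)(m\zeta)$. Then \eqref{Ur} bounds the last term of \eqref{gla}, and
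\[\|\p\psi\|^2_{r<2}+\|\p\zeta\|^2\lesssim\mathcal R_1 .\]

For $r>2$ we use Morawetz's method \cite{Mo,MS}. For the flat equation and $U=r\psi$, the multiplier $2\f U_r+(\f'-\g)U$ produces the density
\begin{equation}\label{mor}
(2\f'-\g)U_r^2+\g U_t^2+(2\f/r-\g)r^{-2}|\nabla_SU|^2+\tfrac12(\g''-\f''')U^2 .
\end{equation}
Take $\f$ nondecreasing, zero near $r=1$, and equal to $2-r^{-\mu}$ for $r\ge2$. Take $0\le\g\le\min(\f',\f/r)$ with $\g\approx r^{-1-\mu}$ for $r\ge2$. The last term of \eqref{mor} contributes $O(\cL^2)$, the variable coefficients $O(\d\X^2)$, the weight $m$ contributes $O(\E^2)$, and the source $O(\cS\X)$. Since $r^{-1}\le\gamma+T^\mu r^{-1-\mu}$, we obtain altogether
\[\X^2\lesssim T^\mu\big((\cS+\E+\cL)\X+\cS^2+\E^2+\d\X^2\big).\]
By \eqref{en}, $\E^2\lesssim\cS\X+\d\X^2$. The part of $\cL$ coming from $t\ge t_0$ is $\lesssim\E$, because $\gamma=1$ there. This proves \eqref{long}.

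{\it Existence.} For given smooth $F,g_1,g_2$, solve \eqref{L} by Galerkin's method in rotation invariant subspaces of $H^1\times H^1(S^2)$. The energy identity holds for the approximations. It also bounds their $Z$-derivatives, after the boundary sources and commutators are integrated by parts in $t$. Normal derivatives are read off from \eqref{La}. The terms $O(\d)$ in \eqref{sources} are then included by a Neumann series. It converges by \eqref{short}, and does so in every Sobolev norm by the commutation argument in Step 3 below.
\end{proof}

\section{Existence up to time $\delta^{-M}$}\label{sec-exist}

\begin{proof}[Proof of Proposition \ref{exist}]
We may assume $n\ge n_0$ and $\theta<1/4$. Let $T=\delta^{-M}$. Suppose that $u$ is a smooth solution for $t\le t_0\le T$, and that \eqref{small} holds with $\d=\delta^{1/2}$. Put $X_i=\sum_{j\le i}\|r^{-1/2}\bar Z^jDu\|$, with norms over $t\le t_0$.

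{\it Step 1: a crude high order bound.} For $|\alpha|=i\ge1$, symmetry gives
\[\N'(u)Z^\alpha u=Z^\alpha f-R .\]
By the chain rule, each term of $R$ has at least two factors, in each of which between $1$ and $i-1$ fields $Z$ fall on an argument of $\N$. The arguments of $\N_0$ are $\bar Z^{\le1}Du$, those of $\N_1$ are $Du$, and those of $\N_2$ are $Du|_{r=1}$, $\nabla_S^2\eta$ and $V$. Moser's product inequality on unit cubes in $(t,r,\Omega)$ and the trace inequality give
\begin{equation}\label{R}
\begin{gathered}
\|r^{1/2}R_0\|+\|R_1\|_*\le C_i\d X_i,\\
\|R_2\|\le C_i\d\big(\|Z^{\le i}\nabla_S\eta\|+(X_{i-1}X_i)^{1/2}\big).
\end{gathered}
\end{equation}
A rotation field is $O(r)\p$, so $\|r^{-3/2}Z^\alpha\tilde\varphi\|+\|Z^\alpha\eta\|\le C_iX_{i-1}$. The interior equation can be solved for $\p_r^2\tilde\varphi$. By induction on the number of $r$-derivatives, $X_i$ is therefore bounded by its part containing only fields $Z$, plus $C_i(X_{i-1}+\delta)$. Hence \eqref{long} gives, for $i\le N_1:=N-3$,
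\[X_i\le C_i\,\Xi\,(\d X_i+X_{i-1}+\delta),\qquad\Xi=\sigma^{-C}T^{2\mu}.\]
If $\mu$ is small and $K$ is large, the first term is absorbed. By \eqref{small}, $X_0\le CT$. So $X_{N_1}\le C\,\Xi^{N_1}T$.

{\it Step 2: interpolation.} By \eqref{energy}, $r\p\tilde\varphi$ and $\eta$ are $O(\sigma^{-1/2}\delta)$ in $L^2(dt\,dr\,d\Omega)$ on each unit cube. Interpolating with Step 1, we get
\[r|\bar Z^jDu|\le C\sigma^{-1/2}\delta\;\Xi^{\,j+4}\,(T^2/\delta)^{(j+4)/N_1},\qquad j\le n .\]
Choose $\mu$ small, and $N_1$ and $K$ large, in terms of $M,\theta,n$. Then the right side is at most $\delta^{1-\theta}$. This is the claimed bound, and it strictly improves \eqref{small}.

{\it Step 3: all higher derivatives.} Let $i>N_1$ and suppose that $X_{i-1}$ is bounded. Apply \eqref{short} to $Z^\alpha u$. The top order terms are those displayed in \eqref{R}. Their coefficients are bounded independently of $\gamma$, and all other terms are bounded by the induction hypothesis. For large $\gamma$, the terms from $R_0$ and $R_1$ are absorbed because of the factor $\gamma^{-1/2}$, and the first term of $R_2$ because of the factor $\gamma^{1/2}$ on the left. The second term of $R_2$ is absorbed by Young's inequality. Thus every $X_i$ is bounded, uniformly in $t_0$.

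The commutators $[Z^\alpha,\N'(u)]$ have the same structure. So the same argument, with Moser's inequality for the lower order terms, gives tame estimates on bounded time intervals:
\[\|\dot u\|_{H^i}\le C_i\big(\|f\|_{H^{i+C}}+\|u\|_{H^{i+C}}\|f\|_{H^C}\big),\]
where now the constants may depend on $\sigma$ and $T$.

{\it Step 4: continuation.} We use the Nash--Moser theorem \cite[II.3.1.1, III.1.1.1]{Ha}: a smooth tame map between tame spaces is locally invertible if its derivative is invertible on an open set and the family of inverses is continuous and tame. Extend $u$ smoothly a little past $t_0$, and call the extension $u_a$. By Proposition \ref{linear} and Step 3, the theorem applies to $v\mapsto\N(u_a+v)-\N(u_a)$ on smooth even functions which vanish for $t\le t_0$ and obey our support condition. The residual $\N(u_a)$ vanishes to infinite order at $t_0$. Hence $-\chi((t-t_0)/s)\N(u_a)$, restricted to $t\ge t_0$, tends to zero in $C^\infty$ as $s\to0$. For small $s$ it lies in the range of our map, and the solution continues to $t_0+s$.

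This applies in particular at $t_0=0$. By Steps 2 and 3, the solution therefore reaches $T$. Finally, the difference $v$ of two solutions satisfies $\N'(u)v=O(|\bar Z^{\le3}v|^2)$. By \eqref{short} and interpolation, $\|v\|_{H^1}\le C\|v\|_{H^1}^{3/2}$ on short intervals after the last time at which they agree. So $v=0$.
\end{proof}

\section{Location of the weakly damped modes}\label{sec-modes}

From now on $5\le T\le\delta^{-M}$. We use Proposition \ref{exist} with $M+1$ in place of $M$, so that the solution exists up to time $T+1$. Each function $v$ that we meet has $n$ derivatives of size at most $\delta^{-CM}\nu^{-2n}$. If $n$ is large, interpolation gives
\begin{equation}\label{interp}
\|\bar Zv\|\le C\nu^{-3}\|v\|+\delta^{10}
\end{equation}
in all our weighted $L^2$ norms. Thus a bound $\la$ for a function also holds for any bounded number of its derivatives, up to a negligible error. We use this without further comment.

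The function $\Phi=\tilde\varphi-\chi\eta\tilde\varphi_r$ is defined in $r\ge1$ and agrees with the Eulerian potential up to cubic terms. We now write $u=(\Phi,\eta)$. Then $r|\bar Z^jDu|\la\delta$ for bounded $j$, and $\|Du(t)\|_{L^2}\la\delta$. Since $\mathcal H=2-(\Delta_S+2)\eta+2\eta(\Delta_S+1)\eta+\cdots$, Taylor expansion of \eqref{euler} gives
\begin{equation}\label{semi}
\Phi_{tt}-\Delta\Phi=q_0\quad(r>1),\qquad\Phi_r-\eta_t=q_1,\quad\Phi_t-\K\eta=q_2\quad(r=1).
\end{equation}
Here $q$ is the sum of a term of size $O(\delta)$ supported in $t\le0$, of cubic terms, and of the quadratic form $Q(u,u)$ with components
\begin{align*}
Q_0&=-\tfrac12\p_t\big(|\nabla\Phi|^2-(1-b)\Phi_t^2\big)-\div(\Phi_t\nabla\Phi),\\
Q_1&=\nabla_S\eta\cdot\nabla_S\Phi-\eta\Phi_{rr},\\
Q_2&=-\eta\Phi_{tr}-\tfrac12|\nabla\Phi|^2+\tfrac12\Phi_t^2+\sigma\big(k\langle\eta^2\rangle+2\eta(\Delta_S+1)\eta+{\rm const}\,\langle\eta\rangle^2\big).
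\end{align*}
We put $|||q|||=\|r^{1/2}q_0\|+\|q_1\|+\|q_2\|$ and $S=\delta+|||q|||$, with norms over $t\le T+1$.

For any solution $(\psi,\xi)$ of \eqref{lin}, Green's formula gives
\begin{equation}\label{green}
\frac{d\mathcal W}{dt}=[q;\psi,\xi]:=\int q_0\psi-\int_{S^2}(q_1\psi+q_2\xi),
\end{equation}
where $\mathcal W=\int(\Phi_t\psi-\Phi\psi_t)+\int_{S^2}(\eta\psi-\Phi\xi)$.

We also use Morawetz's estimate for the Dirichlet problem outside a ball \cite{Mo,MS}. For $t\ge t_1$ and $\mu>0$, it states that
\begin{multline}\label{dir}
\|r^{-\frac{1+\mu}2}(\p\psi,\psi/r)\|+\|\psi_r\|_\p\\
\le C_\mu\big(\|\p\psi(t_1)\|_{L^2}+\|r^{\frac{1+\mu}2}(\psi_{tt}-\Delta\psi)\|+\|\psi|_{r=1}\|_{H^2}\big).
\end{multline}
Nonzero boundary values are removed by subtracting an extension. We take $T^\mu\le\nu^{-1}$.

In the rest of this section and in the next, the data are axisymmetric. By uniqueness, so is the solution. Let $Y_l$ be the zonal harmonic with $\langle Y_l^2\rangle=1$; only even $l$ occur. With time dependence $e^{-i\tau t}$, the outgoing Dirichlet to Neumann symbol is
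\[\tau h_l'(\tau)/h_l(\tau)=-\alpha_l(\tau)+i\tau\beta_l(\tau),\qquad h_l=h_l^{(1)} .\]
By Section \ref{app}, $\alpha_l$ decreases in $|\tau|$. So there is a unique $\omega_l>0$ with
\[\omega_l^2=\sigma\lambda_l\,\alpha_l(\omega_l).\]
When no argument is shown, $\alpha_l$ and $\beta_l$ are evaluated at $\omega_l$. Put $e_l(r)=h_l(\omega_lr)/h_l(\omega_l)$. The {\it weakly damped} degrees are
\[\mathcal I=\{l\text{ even}:\ 2\le l\le\nu^{-1},\ \beta_l\le\nu^{C_0}\},\]
where the absolute constant $C_0$ is chosen in Section \ref{sec-axi}.

Let $\chi_T(t)$ be a cutoff equal to $1$ for $t\le T$ and $0$ for $t\ge T+1$. Write $\chi_T\Phi|_{r=1}=\sum\Phi_l(t)Y_l$. For $l\in\mathcal I$, define a slowly varying amplitude $a_l$ by $\hat a_l(s)=\chi(|s|/\nu^3)\hat\Phi_l(\omega_l+s)$. Then
\begin{equation}\label{tail}
|a_l(t)|\la\delta\,\big(1+{\rm dist}(t,[-1,T])\big)^{-2}.
\end{equation}
Set
\begin{gather*}
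u^\osc=2\,\Re\sum_{l\in\mathcal I}e^{-i\omega_lt}\Big(a_l(t-r+1)e_l(r),\,-\frac{i\alpha_l}{\omega_l}a_l(t)\Big)Y_l,\\
u^\rad=u-u^\osc,\qquad\a=\max_{l\in\mathcal I}\|a_l\|_{L^4(\mathbb R)}^2 ,
\end{gather*}
with $\a=0$ if $\mathcal I$ is empty.

\begin{Lemma}\label{split}
On $-1\le t\le T$, $r\le3T$, we have
\begin{equation}\label{rad}
\|r^{-1/2}Du^\rad\|+\|r^{-3/2}\Phi^\rad\|+\sum_{l\in\mathcal I}\|a_l'\|_{L^2(\mathbb R)}\la S\la\delta+\a .
\end{equation}
On the part of this region where $t\ge0$,
\begin{equation}\label{qerr}
|||q-Q(u^\osc,u^\osc)|||\la\delta(\delta+\a).
\end{equation}
\end{Lemma}

\begin{proof}
Solve the wave equation with source $\chi_Tq_0$ and Dirichlet data $\sum\Phi_lY_l$. The solution equals $\Phi$ for $t\le T$. By \eqref{dir} with $t_1=T$, its normal derivative is $\la S$ in $L^2(t\ge T)$. It is the sum of the outgoing extension of the boundary data and a solution with zero boundary data, whose normal derivative is $\la S$ by \eqref{dir}. Eliminating $\chi_T\eta$ from the boundary conditions in \eqref{semi}, we obtain for $l\le\nu^{-1}$
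\[\|F_l\hat\Phi_l\|_{L^2(d\tau)}\la S,\qquad F_l(\tau)=\tau^2-\sigma\lambda_l\alpha_l(\tau)+i\sigma\lambda_l\tau\beta_l(\tau).\]
By monotonicity, $|\Re F_l|\ge|\tau^2-\omega_l^2|$. If $l\notin\mathcal I$ and $||\tau|-\omega_l|\le2\nu^3$, then $\beta_l(\tau)\ge\nu^{C_0}/2$, because $\tau^{-2l}\beta_l(\tau)$ is nonincreasing and $\beta_l(\tau)$ is nondecreasing. Degrees $l>\nu^{-1}$ are negligible by smoothness. It follows that $a_l'$ and the boundary value of $\Phi^\rad$ are $\la S$ in $L^2$. By the last equation of \eqref{semi}, so is $\eta^\rad$.

Put $\tilde e_l=e^{-i\omega_l(r-1)}re_l$. The wave operator maps the $l$-th term of $\Phi^\osc$ to $2r^{-1}a_l'\tilde e_l'Y_l$ times a phase, and $|\tilde e_l'|\la r^{-2}$ by \eqref{profile}. Also $\|\p\Phi^\osc(-1)\|_{L^2}\la\delta$ by \eqref{tail}. So \eqref{dir} gives the first inequality in \eqref{rad}.

Both $r|Du|$ and $r|Du^\osc|$ are $\la\delta$. Hence quadratic terms with a factor $u^\rad$ have norm $\la\delta S$. Since $|e_l|\le1/r$, quadratic terms in $u^\osc$ have norm $\la\a$; the radial integration costs only a logarithm of $T$. Cubic terms gain a further factor $\delta$. Thus $S\la\delta+\a+\delta S$, and the remaining claims follow.
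\end{proof}

\section{Analysis of the axisymmetric case}\label{sec-axi}

Fix $l\in\mathcal I$ and drop the subscript. Put $\mathsf L=l(l+1)$, $\kappa=\sigma(k-2)$ and $v_0=-\kappa/(4\omega^2)$, and define
\[v(r)=\frac1r\Big(v_0\cos2\omega(r-1)+(1+v_0)\frac{\sin2\omega(r-1)}{2\omega}\Big).\]
Then $v(1)=v_0$ and $v'(1)=1$. With $\tilde e=\Re e_l$, the following are solutions of \eqref{lin}:
\[u_*=\Big(\tilde e(r)\sin\omega t,\ \frac\alpha\omega\cos\omega t\Big)Y_l,\qquad(\psi_*,\xi_*)=(-2\omega v(r)\sin2\omega t,\ \cos2\omega t).\]
The first is a standing shape oscillation. The second is a radial sound wave of twice the frequency. The next lemma says that they are always coupled.

\begin{Lemma}[Fermi golden rule]\label{FGR}
Let $C_0$ be large and $2\le R\le\beta^{-1/2}$. The time average of $(4\pi)^{-1}[Q(u_*,u_*);\psi_*,\xi_*]$, with the volume integral restricted to $r<R$, equals $c_l+O\big(\nu^{-C}(R^{-2}+R\beta^{1/2})\big)$. Here $C$ is independent of $C_0$ and $R$, and
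\begin{equation}\label{cl}
-8c_l=3\alpha^2-4\alpha+\mathsf L-3\omega^2+3\alpha\kappa+4(2+b)\omega^4I,\qquad I=\int_1^\infty v|e_l|^2r^2dr .
\end{equation}
Moreover, $c_l\le-1/2$ for every $l\in\mathcal I$.
\end{Lemma}

\begin{proof}
We have $\tilde e(1)=1$, $\tilde e'(1)=-\alpha$ and $\tilde e''(1)=2\alpha+\mathsf L-\omega^2$. Each of $\cos2\omega t\cos^2\omega t$, $-\cos2\omega t\sin^2\omega t$ and $\sin2\omega t\sin\omega t\cos\omega t$ has mean $1/4$. By \eqref{profile} and \eqref{imag}, boundary terms at $R$, and the replacement of $\int_1^Rv\tilde e^2r^2dr$ by $I$, are within the stated error. We omit them.

After integration by parts, $Q_0$ contributes
\[\frac{\omega^2}2\int_1^R\Big[v\Big(\tilde e'^2+\frac{\mathsf L\tilde e^2}{r^2}\Big)-\tilde e\tilde e'v'+(1-b)\omega^2v\tilde e^2\Big]r^2dr+\frac{\alpha\omega^2v_0}2 .\]
Use $\tilde e'^2+\mathsf L\tilde e^2/r^2=\frac12\Delta(\tilde e^2)+\omega^2\tilde e^2$ and $\Delta v=-4\omega^2v$. The expression becomes
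\[\tfrac12\omega^2\big(1+2\alpha v_0-(2+b)\omega^2I\big).\]
The term $Q_1$ contributes $\frac12\alpha\omega^2v_0-\alpha^2v_0$. Since $\sigma(\mathsf L-2)\alpha=\omega^2$, the term $Q_2$ contributes
\[-\tfrac14\alpha^2-\tfrac18(\alpha^2+\mathsf L+\omega^2)+\alpha^2v_0+\tfrac12\alpha .\]
Adding the three contributions gives \eqref{cl}.

The terms of \eqref{cl} have both signs, and $I$ is oscillatory. We bound $I$ by convexity. By \eqref{profile}, $g(r)=r|e_l|^2$ is a convex combination of negative powers of $r$. Hence $g(r)=\int_0^\infty e^{-x(r-1)}d\varpi(x)$ for a probability measure $\varpi$. The differential equation for $e_l$, with $e_l'(1)=-\alpha+i\omega\beta$, gives its first two moments:
\[\int x\,d\varpi=-g'(1)=2\alpha-1,\qquad\int(x^2+4\omega^2)\,d\varpi=g''(1)+4\omega^2=2\mathsf D,\]
where $\mathsf D=\alpha^2+\mathsf L+\omega^2+\omega^2\beta^2$. Integrating first in $r$, and then applying Jensen's inequality, we get
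\[\omega^4I=\omega^4\int\frac{1+v_0(1+x)}{x^2+4\omega^2}\,d\varpi\ \ge\ \frac{\omega^4}{2\mathsf D}-\frac{\kappa\alpha}8 .\]
Insert this in \eqref{cl} and express $\mathsf L$ through $\mathsf D$. As $b\ge0$,
\[-8c_l\ \ge\ 2\alpha(\alpha-2)+\frac{(\mathsf D-2\omega^2)^2}{\mathsf D}-\omega^2\beta^2-\frac{b\kappa\alpha}2 .\]
For $l\in\mathcal I$ we have $\alpha\ge3$ by \eqref{alpha3}, while $\omega\beta$ and $\kappa$ are small. So $-8c_l\ge4$.
\end{proof}

\begin{Remark}{\rm For fixed $l$, the expression \eqref{cl} tends to $(l+1)(4l-1)$ as $\sigma\to0$. This is the regime treated formally in \cite{LH}. The lemma also covers $l\sim1/\sigma$, where the bubble is many wavelengths across.}\end{Remark}

\begin{proof}[Proof of Proposition \ref{decay}]
We test \eqref{semi} against a second harmonic built from the solution itself; see \cite{KM} for a related device. Let $l$ attain the maximum in $\a$, and put $z=a_l^2$. Then $\|z\|=\a$ and $\|z'\|\la\delta S$. Let $(\psi,\xi)$ be the radial solution of \eqref{lin} with $\xi=2\Re(ze^{-2i\omega t})$. It is a superposition of waves like $(\psi_*,\xi_*)$ with frequencies near $2\omega$. Thus $r\psi=f_+(t+r)+f_-(t-r)$, where $f_\pm$ and their derivatives are $\la\a$ in $L^2$.

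Integrate \eqref{green} over $[-1,T]$. We have $\mathcal W(-1)=0$. We also have $|\mathcal W(T)|\la\delta\a$, by the energy bound; in the term $\int\Phi\psi_t$, write $r\psi_t=\p_r(f_+-f_-)$, integrate by parts, and use Hardy's inequality. All sources are supported in $r\le3T$, where $\|r^{-1/2}\psi\|\la\a$. So, with volume integrals restricted to $r\le3T$, \eqref{qerr} gives
\begin{equation}\label{test}
\Big|\int_{-1}^T[Q(u^\osc,u^\osc);\psi,\xi]\,dt\Big|\la\delta\a+\delta\a^2 .
\end{equation}

We now bound the left side from below. Let $R=\nu^{-C_1}$. By \eqref{profile}, the region $r>R$ contributes at most $\nu^{-C}(\nu^{C_0}+R^{-2})\a^2$, with $C$ independent of $C_0$ and $C_1$. In $r<R$ we make the following changes:
\begin{itemize}
\item replace each $a_{l'}(t-r+1)$ by $a_{l'}(t)$, and drop the derivatives of $a_{l'}$;
\item replace $\psi$ by $2\Re(-2i\omega v(r)z(t)e^{-2i\omega t})$;
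\item extend the time integral to $\mathbb R$.
\end{itemize}
By \eqref{rad} and \eqref{tail}, the total error is $\la\delta S\a$.

Since $\psi$ and $\xi$ are radial, products of modes of different degrees integrate to zero. The square of the mode $l'$ has time frequencies within $4\nu^3$ of $0$ or $\pm2\omega_{l'}$. By \eqref{gap}, distinct $\omega_{l'}$ differ by at least $c\sigma^{1/2}\gg\nu^3$. So only the terms $a_l^2\bar z$ and $\bar a_l^2z$ survive the time integration, and they give a constant times $\int|z|^2=\a^2$.

To find the constant, replace $e_l$ by its real part, using \eqref{imag}, and take $a_l\equiv i/2$. The mode is then $u_*$, the test solution is $-\frac12(\psi_*,\xi_*)$, and $|z|^2=1/16$. By Lemma \ref{FGR}, the constant is
\[-32\pi c_l+O\big(\nu^{-C}(R^{-2}+R\nu^{C_0/2})\big).\]
Choose first $C_1$ and then $C_0$ large. The constant is then at least $1$, even after the contribution of $r>R$ is subtracted. Now \eqref{test} and \eqref{rad} give $\a^2\la\delta\a+\delta\a^2$. Therefore
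\begin{equation}\label{final}
\a+S\la\delta .
\end{equation}

By Sobolev's inequality, the contribution of $u^\osc$ to $\mathcal A$ is $\la\a^{1/2}$ in $L^4(0,T)$. That of $u^\rad$ is $\la\delta$ in both $L^2(0,T)$ and $L^\infty(0,T)$. Hence $\int_0^T\mathcal A^4dt\la\delta^2$.
\end{proof}

\subsection{The lower bound for the lifetime: proof of Theorem \ref{sharp}(a)}

Fix an even $l\ge8K$, and a nonzero bump function $f\ge0$ supported in $(1,2)$. Take the data $\eta=0$, $\varphi=0$, $\varphi_t=c\delta f(r)Y_l$. They vanish near the boundary, so they are compatible, and they have size $\delta$ if $c$ is small. With $R=\sigma^{-1/2}$, apply \eqref{green} to
\[(\psi,\xi)=e^{i\omega_lt}\big(\chi(r/R)\,\Re e_l(r),\ i\alpha_l/\omega_l\big)Y_l .\]
This solves \eqref{lin} except in $R<r<2R$. There $e_l=O(\sigma^{l/2})$ by \eqref{profile}, so the cutoff adds an error $\la\delta^5$ to $\mathcal W'$. Since $e_l\to r^{-l-1}$ on $[1,2]$ as $\sigma\to0$, we have $|\mathcal W(0)|\ge c'\delta$.

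By \eqref{qerr} and \eqref{final}, the part $q-Q(u^\osc,u^\osc)$ of the source changes $\mathcal W$ by $\la\delta^2t^{1/2}$ in time $t$. Every term of $Q(u^\osc,u^\osc)$ carries a phase $e^{i(\omega_l\pm\omega_{l_1}\pm\omega_{l_2})t}$, whose frequency is at least $c\sigma^{3/2}$ in modulus by \eqref{nonres}. Integrating by parts, and using $|a_{l_i}|+\|a_{l_i}'\|\la\delta$, we find
\[|\mathcal W(t)-\mathcal W(0)|\la\delta^2(1+t)^{1/2}+\delta^5t .\]
So $|\mathcal W(t)|\ge c'\delta/2$ up to a time $T_1=\nu^{C}\delta^{-2}$.

Now use Lemma \ref{split} with $T=T_1$. It gives $\|\mathcal W\|_{L^2(0,T_1)}\la\sum\|a_{l'}\|+\delta$. The last equation of \eqref{semi} gives $\|a_{l'}\|\la\|\eta\|_{L^2(0,T_1)}+\delta$. Hence $\|\eta\|^2_{L^2(0,T_1)}\ge\nu^C\delta^2T_1$. Since $|\eta|\le\delta/\nu$, we have $\|\eta(t)\|_{L^2}\ge\nu^C\delta$ on a set of times of measure at least $\nu^CT_1$. Renaming $\theta$ completes the proof.\qed

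\section{Analysis of the rotating case}\label{sec-rot}

We prove Theorem \ref{sharp}(b). The data will have more angular momentum than their energy can carry away as sound. Such a comparison of two conserved quantities recalls Friedman's argument for ergoregions \cite{Fr}. Let $\vartheta$ be the azimuthal angle, $T=\delta^{-M}$ and $R=\sigma^{-1/4}$. Let $l$ be a large even integer, independent of $\sigma$, and write $(\Omega_1+i\Omega_2)^l=Y^c+iY^s$.

{\it The data.} Take $\eta=c\delta Y^s$, constant as a formal series in $t$, and let the boundary value of $\varphi$ at $t=0$ be $c\sigma^{1/2}\delta Y^c$. Condition \eqref{kin} says that $\p_{\bf n}\varphi=0$. Condition \eqref{dyn} is then a Hamilton--Jacobi equation which determines all time derivatives of the boundary value. The boundary is noncharacteristic, so \eqref{mass} determines all remaining derivatives of $\varphi$ there. Each of them is $O(\sigma^{1/2}\delta)$.

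Borel's lemma provides $\tilde\varphi(0)$ and $\tilde\varphi_t(0)$ with these Taylor series at $r=1$. They are compatible, and they have size $\delta$ if $c$ is small. We may take them even and invariant under rotation by $2\pi/l$. The solution keeps these symmetries, and $E\approx\sigma\delta^2$.

{\it The angular momentum.} Put $J(t)=\int\chi(r/R)\rho\varphi_\vartheta\,dx$. Writing $\rho=1+(\rho-1)$, and integrating the first part in $\vartheta$, we get
\begin{equation}\label{J}
J=\int_{S^2}\tilde\varphi\,(1+\eta)^2\eta_\vartheta\,d\Omega+O(RE).
\end{equation}
Since $RE\approx\sigma^{3/4}\delta^2$, we have $J(0)\approx\sigma^{1/2}\delta^2$. The pressure \eqref{dyn} exerts no net torque, because rotations preserve area and volume. So
\[J'=R^{-1}\int\chi'(r/R)\rho\varphi_r\varphi_\vartheta\,dx .\]
In $r\ge2$, let $\varphi^\perp$ be $\varphi$ minus its mean in $\vartheta$. The mean of $\rho\varphi_r$ in $\vartheta$ does not contribute to $J'$, and so
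\begin{equation}\label{Jp}
|J'|\le C\int_{R<r<2R}|\p\varphi^\perp|^2dx .
\end{equation}

{\it The flux.} Let $\f$ be a smooth function of $r/R$, with $\f'>0$, which equals $(r/R)^j$ for $r\le R$ and $3-(R/r)^\mu$ for $r\ge2R$. Here $j=4K(M+2)$ and $T^\mu\le\nu^{-1}$. Take $\g=c\f'$ with $c$ small, and apply \eqref{mor} to $U=r\varphi^\perp$, cutting off the multiplier in $2<r<3$. The function $U$ contains only harmonics of degree at least $l$, and $|\f'''|\le C\f/r^3$. So for large $l$ the last term of \eqref{mor} is absorbed by the third, and the density controls
\[\mathcal M=\int_0^T\!\!\int_{r>3}\f'|\p\varphi^\perp|^2dx\,dt .\]
The terms at $t=0$ and $t=T$ are $O(E)$. The region $2<r<3$ contributes $\la R^{-j}T\delta^2=\delta^4$.

The nonlinearity evaluated at the azimuthal mean of $\varphi$ is axisymmetric. Hence, in $L^2(S^2)$, the source $q_0^\perp$ is $\la(\delta/r)|\bar Z^{\le1}\p\varphi^\perp|$. Also $\f/r\le CT^\mu\f'$ on the support of the solution. By \eqref{interp}, the source contributes $\la\delta\mathcal M+\delta^4$. It follows that $\mathcal M\le CE$.

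Since $\f'\approx1/R$ on $[R,2R]$, \eqref{Jp} gives $|J(t)-J(0)|\le CRE$ for $t\le T$. So the integral in \eqref{J} remains at least $c\sigma^{1/2}\delta^2$. On the other hand, $\|\tilde\varphi(t)\|_{L^2(S^2)}\le CE^{1/2}\le C\sigma^{1/2}\delta$ on $r=1$. Therefore $\|\eta_\vartheta(t)\|_{L^2}\ge c\delta$ for all $t\le T$.\qed

\section{Appendix: Properties of $h_l$, $\omega_l$ and $e_l$}\label{app}

Everything below follows from the Wronskian $\Im(\bar h_lh_l')=\tau^{-2}$ and the classical formula \cite[\S10.49(iv)]{DLMF}
\[|\tau h_l(\tau)|^2=\sum_{j=0}^lc_{l,j}\tau^{-2j},\qquad c_{l,j}=4^{-j}\binom{2j}j\frac{(l+j)!}{(l-j)!}\le\mathsf L^j,\qquad\mathsf L=l(l+1).\]
They give
\[\beta_l(\tau)=|\tau h_l(\tau)|^{-2},\qquad\alpha_l(\tau)=1+\sum_jjp_j,\qquad p_j=\beta_l(\tau)c_{l,j}\tau^{-2j}.\]
The $p_j$ form a probability distribution, whose mean decreases with $|\tau|$. Thus $1\le\alpha_l\le l+1$ and $\sigma\lambda_l\le\omega_l^2\le\sigma\lambda_l(l+1)$. Also
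\[\alpha_l(\tau)-1\le l(1-\beta_l(\tau)),\qquad1-\beta_l(\tau)\le2\mathsf L/\tau^2 .\]

\subsection{The profiles}
Take $\tau=\omega_l$ and $2\le l\le\nu^{-1}$. Then
\begin{equation}\label{profile}
\begin{gathered}
|re_l|^2=\sum_jp_jr^{-2j}\le\min(1,\beta_l+r^{-2}),\qquad|\p_r^ie_l|\la|e_l|,\\
\big|\p_r\big(e^{-i\omega_lr}re_l\big)\big|\la r^{-2},
\end{gathered}
\end{equation}
for bounded $i$. The derivative bounds follow from $e_l'/e_l=-\alpha_l(\omega_lr)/r+i\omega_l\beta_l(\omega_lr)$ and the differential equation. Next, $|re_l|^2(\arg e_l)'=\omega_l\beta_l$, and $|re_l|^2$ decreases to $\beta_l$. So $|\Im e_l|\le\omega_l\beta_l^{1/2}$, and then
\begin{equation}\label{imag}
|\p_r^i\Im e_l|\la\beta_l^{1/2}.
\end{equation}
The constants in \eqref{profile} and \eqref{imag} do not depend on $C_0$. Since $\omega_l^2\ge\frac23\sigma\mathsf L$, we have $p_j\le\beta_l(3/2\sigma)^j$. If $C_0\ge3$, then $p_0+p_1+p_2=O(\nu)$ for $l\in\mathcal I$, and so
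\begin{equation}\label{alpha3}
\alpha_l\ge3,\qquad l\in\mathcal I .
\end{equation}

\subsection{Spacing of the frequencies}
Let $l\ge2$ and $\tau'=e^{1/(l+1)}\tau$. The ratio of the weights $p_j$ for $(l+1,\tau')$ and for $(l,\tau)$ is proportional to $\frac{1+x}{1-x}e^{-2x}$, where $x=j/(l+1)$. This increases with $j$, so $\alpha_{l+1}(\tau')\ge\alpha_l(\tau)$. Moreover,
\[\log\frac{\lambda_{l+1}}{\lambda_l}\ge\frac1{l-1/2}+\frac1{l+5/2}\ge\frac2{l+1}.\]
Taking $\tau=\omega_l$, we conclude that $\omega_{l+1}\ge e^{1/(l+1)}\omega_l$. Hence $\omega_l/(l+1)$ is increasing, and
\begin{equation}\label{gap}
\omega_{l+1}-\omega_l\ge\frac{\omega_l}{l+1}\ge\frac23\sigma^{1/2}.
\end{equation}

\subsection{Absence of three-wave resonances}
For fixed $l\ge2$ there is $c>0$ such that, for small $\sigma$,
\begin{equation}\label{nonres}
|\omega_l\pm\omega_{l_1}\pm\omega_{l_2}|\ge c\sigma^{3/2}\qquad\text{for all }l_1,l_2\ge2 .
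\end{equation}
Indeed, for each fixed degree $i$ we have $\alpha_i(\tau)=i+1-\tau^2/(2i-1)+O(\tau^4)$. Therefore
\[\omega_i=\sigma^{1/2}w_i\big(1-\sigma d_i+O(\sigma^2)\big),\qquad w_i=\sqrt{(i+1)\lambda_i},\qquad d_i=\frac{\lambda_i}{2(2i-1)} .\]
Fix $l_*$ so large that $\omega_{l_*}/(l_*+1)\ge2\omega_l$ for small $\sigma$. If $\max(l_1,l_2)>l_*$, then by \eqref{gap} each of $|\omega_{l_1}\pm\omega_{l_2}|$ is either $0$ or at least $2\omega_l$, and \eqref{nonres} holds. Finitely many pairs remain. For these, \eqref{nonres} is clear unless $w_i=w_{i'}+w_{i''}$ for some ordering of the three degrees. In that case $i>i',i''$. Since $d_i$ is strictly increasing, $w_id_i>w_{i'}d_{i'}+w_{i''}d_{i''}$, so the term of order $\sigma^{3/2}$ does not vanish.

\end{document}
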